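# Granulometric Smoothing and the Variation of Maximal Functions on Geodesic Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a function of bounded variation on a geodesic metric measure space, the variation of its uncentered Hardy–Littlewood maximal function is shown to be at most a constant times that of the function. The space is only required to satisfy a Poincaré inequality and a volume bound for Minkowski sums. This settles the endpoint question of Hajłasz and Onninen for the uncentered operator on the Heisenberg groups, on all Carnot groups of step two, on complete manifolds with nonnegative Ricci curvature and on compact manifolds. The proof inflates balls around the high points of a smoothed pilot function until they meet its low points. Two examples show that the volume bound cannot be weakened to doubling, and that the family of all balls cannot be replaced by an arbitrary subfamily. The latter answers a question of Weigt.

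## 1 Introduction

Averaging a function tends to make it more regular. Is this still so when the largest average is selected at each point? On a metric measure space $(X,d,\mu)$, the uncentered Hardy–Littlewood maximal function is

$$\mathcal Mf(x)=\sup_{D\ni x}\frac1{\mu(D)}\int_D|f|\,d\mu ,\tag{1.1}$$

where $D$ runs over the open balls. In $\mathbb R^n$, the argument of Kinnunen (1997) shows that $\mathcal M$ is bounded on $W^{1,p}$ for $p>1$. The endpoint question of Hajłasz and Onninen (2004) asks whether

$$\|\nabla\mathcal Mf\|_{L^1}\le C\|\nabla f\|_{L^1}.\tag{1.2}$$

Kinnunen's argument does not reach this case, because $\mathcal M$ is unbounded on $L^1$.

The Euclidean problem has a large literature. On the line it was solved by Tanaka (2002) and Aldaz and Pérez Lázaro (2007), and for centered intervals by Kurka (2015). In higher dimensions, Luiro (2018) treated radial functions and Weigt (2022) treated indicator functions. Weigt (2025) proved the variation bound for general functions and uncentered cubes, by an argument that tiles each cube with smaller ones. More recently, OpenAI (2026) proved the bound for centered discs in the plane. Long (2026) proved it for centered averages over any fixed $C^{1,\theta}$ convex body, in every dimension $n\ge2$.

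Much less is available outside Euclidean space. Carneiro and González-Riquelme (2021) proved (1.2) on the sphere for functions that depend only on the distance to a pole. For general doubling measures, Buckley (1999) showed that the maximal function of a Lipschitz function can be discontinuous. Work on metric spaces has therefore often used a modified operator, as in Kinnunen and Tuominen (2007). We know of no earlier endpoint bound for general functions on a Heisenberg group, or under a lower Ricci bound alone. Balls in these spaces need not be convex or have smooth boundary, and no tiling by balls is available.

This paper proves the endpoint bound for (1.1) on a class of geodesic spaces containing these examples, as well as $\mathbb R^n$. The method has an analogue in set estimation. Following Walther (1997), Bolón et al. (2024) recover a level set on a manifold as a union of balls. Each ball is centered at a point where a pilot function is high, and contains no sample point where it is low. The construction only uses distances, and a volume condition on balls takes the place of Euclidean structure. Here a similar construction produces balls that lie inside a level set of $\mathcal Mf$ and contain a piece of the boundary of the corresponding level set of $f$.

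Several ideas are borrowed. The separation of balls into high and low density, and the treatment of the former, follow Weigt (2022, 2025). Smoothing by quasiminimizers at successive scales follows David and Semmes (1998) and Young (2018). The density and porosity estimates are variants of those in Kinnunen et al. (2013). The main new step is Proposition 4.4, which handles low density balls without any tiling.

Section 2 fixes the notation and Section 3 describes the smoothing scheme. Section 4 states the assumptions and the results. Section 5 presents the two examples, and Section 6 discusses what remains open. The proofs of the results in Section 4 are given in Appendices A–C.

## 2 Preliminaries and notation

### 2.1 Geodesic spaces and balls

A metric space is *proper* if its closed balls are compact. It is *geodesic* if any two points are joined by a curve whose length equals their distance. We write $B_r(x)$ for the open ball, $cD$ for the ball with the same center as $D$ and $c$ times its radius, and $f_D$ for the mean of $f$ on $D$.

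### 2.2 Minkowski operations

For $A\subset X$ and $r>0$, the Minkowski sum and the opening are

$$A\oplus rB=\bigcup_{a\in A}B_r(a),\qquad \Psi_r(A)=\bigcup_{B_r(x)\subset A}B_r(x).$$

In a geodesic space, $(A\oplus rB)\oplus sB=A\oplus(r+s)B$. Moreover, suppose that $d(x,z)=r$, and let $z_t$ be the point at distance $t\in(0,r]$ from $x$ on a geodesic from $x$ to $z$. Then

$$B_t(z_t)\subset B_r(z).\tag{2.1}$$

### 2.3 Variation and perimeter

Let $\operatorname{lip}u(x)=\limsup_{y\to x}|u(y)-u(x)|/d(x,y)$. The variation of $u$ on an open set $V$ is

$$\|Du\|(V)=\inf\Big\{\liminf_j\int_V\operatorname{lip}u_j\,d\mu:\ u_j\text{ locally Lipschitz on }V,\ u_j\to u\text{ in }L^1_{\rm loc}(V)\Big\}.$$

The perimeter of a set $E$ is $P(E,V)=\|D\mathbb 1_E\|(V)$. The space $BV(X)$ consists of the integrable functions of finite variation. On manifolds and Carnot groups, $\|Du\|$ is the usual total variation of the gradient or of the horizontal gradient.

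We use the following standard facts (Miranda, 2003; Ambrosio and Di Marino, 2014). The variation is subadditive and lower semicontinuous under $L^1_{\rm loc}$ convergence. When locally finite, it extends to a Radon measure. It satisfies $\|D|u|\|\le\|Du\|$, $\|D\max\{u,v\}\|\le\|Du\|+\|Dv\|$, and the coarea formula

$$\|Du\|(V)=\int_{\mathbb R}P(\{u>\tau\},V)\,d\tau .$$

### 2.4 Truncated maximal functions

We write $\mathcal M_Rf$ for the supremum in (1.1) over the balls of radius at most $R$.

## 3 The smoothing scheme

Let $f\ge0$ be Lipschitz, let $R<\infty$, and let $V$ be a bounded open set. Define

$$L(\tau)=\{f>\tau\},\qquad \Omega(\tau)=\{\mathcal M_Rf>\tau\},\qquad \omega_\tau(p)=d\big(p,X\setminus\Omega(\tau)\big).$$

The set $\Omega(\tau)$ is the union of the balls of radius at most $R$ on which the mean of $f$ exceeds $\tau$. It is open and contains $L(\tau)$. We call $\omega_\tau(p)$ the *depth* of $p$.

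By the coarea formula, the task is to pay for the boundaries of the sets $\Omega(\tau)$ with the boundaries of the sets $L(\tau)$. The difficulty is that balls of many different sizes could use the same piece of boundary.

Bolón et al. (2024) assume that the level sets are fixed by an opening $\Psi_r$. No such assumption is possible here, so a weaker shape condition is produced by smoothing. A function $h\in L^1(V)$ of finite variation is called *$r$-stable* if

$$\|Dh\|(V)\le\|Dw\|(V)+r^{-1}\|w-h\|_{L^1(V)}\quad\text{for all }w\in L^1(V).\tag{3.1}$$

The scheme has three steps.

*Step 1.* At each scale $2^k$, replace $f$ by a $2^k$-stable pilot $h_k$. Its level sets are close to their openings at that scale and at all smaller ones.

*Step 2.* Given a level $\tau$, choose a ball in an opening of $\{h_k>\tau\}$. Inflate it until it meets the low points $\{h_k<\tau\}$.

*Step 3.* Inflate it slightly further. For most $\tau$, the mean of $f$ on this ball still exceeds $\tau$, and the ball contains a piece of the boundary of $L(\tau)$.

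That piece has positive depth in $\Omega(\tau)$. Balls whose radius is much smaller than its depth cannot use it, and this makes the sum over scales converge.

## 4 Boundedness of the maximal operator

### 4.1 Assumptions on the space

Fix $R\in(0,\infty]$. All radii below are finite.

**Assumptions M (at scale $R$).**

**(M1)** $X$ is proper and geodesic, and $\mu$ is a Borel measure that is positive and finite on balls.

**(M2)** There is $N\ge1$ such that, for every bounded $A\subset X$ and all $0<s<r\le R$,
$$\mu(A\oplus rB)\le(r/s)^N\mu(A\oplus sB).$$

**(M3)** There is $C_P$ such that, for every Lipschitz $u$ and every ball $D$ of radius $r\le R$,
$$\int_D|u-u_D|\,d\mu\le C_P\,r\int_{2D}\operatorname{lip}u\,d\mu .$$

From now on, constants depend only on $N$ and $C_P$ unless stated otherwise, and $a\lesssim b$ means $a\le Cb$.

Assumption (M3) is the usual Poincaré inequality. Assumption (M2) extends the Bishop–Gromov inequality from balls to unions of balls, and it holds in many spaces.

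**Proposition 4.1.** *Assumptions M hold with $R=\infty$ in the following spaces.*

(a) *The Heisenberg groups, and all Carnot groups of step two, with the Carnot–Carathéodory distance and Haar measure.*

(b) *Complete connected $n$-dimensional Riemannian manifolds with $\operatorname{Ric}\ge0$, with constants depending only on $n$.*

(c) *$CD(0,N)$ spaces with $N<\infty$ and a measure of full support, with constants depending only on $N$.*

(d) *Compact connected Riemannian manifolds without boundary.*

*They also hold at every finite scale $R$ on complete connected manifolds with $\operatorname{Ric}\ge-(n-1)K^2$, with constants depending only on $n$ and $KR$.*

### 4.2 Properties of the pilot functions

Throughout this subsection, Assumptions M hold at a finite scale $R$, and $f$ and $V$ are as in Section 3. The first result shows that the smoothing errors are summable over the scales.

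**Proposition 4.2.** *For every $k_0\in\mathbb Z$ there are $2^k$-stable functions $h_k$, $k\ge k_0$, such that*
$$\sum_{k\ge k_0}2^{-k}\|f-h_k\|_{L^1(V)}\le2\|Df\|(V).$$

Given an $r$-stable function, call a ball *admissible* if it lies in $V$ and has radius at most $\min\{r,R\}$.

**Proposition 4.3.** *There are $c_0,\eta_0\in(0,1)$ with the following property. Let $h$ be $r$-stable, and let $E$ be one of the sets $\{h>\tau\}$, $\{h\ge\tau\}$, $\{h<\tau\}$, $\{h\le\tau\}$. Let $D$ be a ball of radius $t$ with $\mu(E\cap D)>0$.*

(a) *If $2D$ is admissible, then $\mu(E\cap2D)\ge c_0\,\mu(2D)$.*

(b) *If $6D$ is admissible, there is $z\in2D$ with $\mu\big(B_{\eta_0t}(z)\setminus E\big)=0$.*

Part (b) is the shape condition announced in Section 3. Up to null sets, it says that $E$ stays within distance $2t$ of its opening $\Psi_{\eta_0t}(E)$.

The next result is the core of the argument. Put $\alpha_0=24^{-N}/2$.

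**Proposition 4.4.** *Let $G\subset V$ be a ball of radius $r\le R$, let $\lambda=f_G$, and let $h$ be $r'$-stable for some $r'\ge r$. If $\mu(G\cap L(\lambda))\le\alpha_0\,\mu(G)$, then*

$$\int_G|f-\lambda|\,d\mu\lesssim\int_G|f-h|\,d\mu+\int_\lambda^\infty\!\!\int_G\omega_\tau\,dP(L(\tau),\cdot)\,d\tau .\tag{4.1}$$

This is a Poincaré inequality in which the radius is replaced by the depth. Only levels above $\lambda$ appear on the right.

### 4.3 The endpoint bound

**Theorem 4.1.** *Suppose that Assumptions M hold at a finite scale $R$, and let $f\in L^1_{\rm loc}(X)$ have locally finite variation. Then $\mathcal M_Rf\in L^1_{\rm loc}(X)$ and, for every bounded open set $U$,*
$$\|D\mathcal M_Rf\|(U)\le C\,\|Df\|(U\oplus4RB).$$

The constant does not depend on $R$, which leads to the main result.

**Theorem 4.2.** *Suppose that Assumptions M hold with $R=\infty$, and let $f\in BV(X)$. Then $\mathcal Mf\in L^1_{\rm loc}(X)$ and*
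$$\|D\mathcal Mf\|(X)\le C\,\|Df\|(X).$$
*If $\|Df\|$ is absolutely continuous with respect to $\mu$, then so is $\|D\mathcal Mf\|$.*

**Remark 4.1.** In the groups and manifolds of Proposition 4.1(a), (b) and (d), Theorem 4.2 says that every $f\in W^{1,1}$ has $\mathcal Mf\in W^{1,1}_{\rm loc}$ and satisfies (1.2). In case (b), the constant depends only on the dimension. No upper curvature bound or injectivity radius is involved. In $\mathbb R^n$, the passage from a variation bound to Sobolev regularity is due to Lahti (2021).

## 5 Two illustrative examples

### 5.1 Doubling is not enough

This example is in the spirit of Buckley (1999). Let $X=\mathbb R$ and $d\mu=w\,dx$, with $w(x)=|x|^{-1/2}$. Every interval $D$ of radius $r$ satisfies $\mu(D)\le Cr\inf_Dw$. Hence $\mu$ is doubling and (M3) holds.

Let $f$ be a tent function supported on $[1,2]$. For $|x|<1/2$,
$$\mathcal Mf(x)=\max_{1\le b\le2}\frac1{\mu((x,b))}\int_1^bf\,d\mu .$$
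Take $0<x<x'<1/2$ and use at $x'$ the value of $b$ that is optimal for $x$. This gives $\mathcal Mf(x')-\mathcal Mf(x)\ge c\,\mu((x,x'))$. Therefore
$$\|D\mathcal Mf\|\big((0,1/2)\big)\ge c\int_0^{1/2}w^2\,dx=\infty .$$
So Theorem 4.2 fails if (M2) is weakened to doubling.

### 5.2 Arbitrary families of balls

For a family $\mathcal F$ of balls, let
$$\mathcal M_{\mathcal F}f(x)=\max\Big\{f(x),\ \sup_{x\in D\in\mathcal F}f_D\Big\}.$$
Weigt (2025, Section 2) proves a variation bound for operators of this form under a completeness condition on the family. He leaves open whether that condition can be dropped. It cannot, even for finite families of discs.

Let $m\ge1$, $\theta=1/(4m)$ and $v_i=i/(2m)$. Given $1=a_0>a_1>\dots>a_m>0$, define $f$ on the rectangle $(-2,3)\times(-2,1)$ by

$$f(y)=\begin{cases}v_i,&a_{i+1}\le y_2<a_i,\quad 0\le i<m,\\ v_m,&0\le y_2<a_m,\\ 1,&y_2<0.\end{cases}$$

Put $f=0$ elsewhere. The variation of $f$ is bounded by an absolute constant.

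We use discs that have a fraction $\theta$ of their area below the horizontal axis. Such a disc of radius $\rho$ cuts the axis in a chord of length at most $C\theta^{1/3}\rho$.

Given $a_i$, there is a finite family $\mathcal F_i$ of these discs, with disjoint closures, chords in $(0,1)$ and radii below $a_i/2$, whose radii add up to at least $c\theta^{-1/3}$. Indeed, while the sum is smaller than this, the chords cover at most half of $(0,1)$. A row of much smaller discs along the rest of the interval then increases the sum by at least $1/8$.

Next choose $a_{i+1}>0$ below the centers of all discs in $\mathcal F_i$. Take it so small that the strip $0\le y_2<a_{i+1}$ occupies at most a fraction $\theta$ of each of them. Then
$$v_i+\theta/2\le f_D\le v_i+2\theta=v_{i+1}\qquad(D\in\mathcal F_i).$$

Let $\mathcal F=\bigcup_{i<m}\mathcal F_i$ and $v_i<\lambda<v_i+\theta/2$. Above the line $y_2=a_{i+1}$, the set $\{\mathcal M_{\mathcal F}f>\lambda\}$ coincides with the union of $\mathcal F_i$. Its perimeter is thus at least $c\theta^{-1/3}$. By the coarea formula,
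$$\|D\mathcal M_{\mathcal F}f\|(\mathbb R^2)\ge m\cdot\frac\theta2\cdot c\theta^{-1/3}\ge c'm^{1/3},$$
which is unbounded in $m$. The scheme of Section 3 fails here because its inflated balls need not belong to $\mathcal F$.

## 6 Discussion and future work

The endpoint bound for the uncentered operator has been derived from two intrinsic properties of the space. Three questions remain.

First, Assumption (M2) is applied to unions of more than one ball only in Lemma A.1 and in extending doubling to radii of order $R$. If its version for single balls were sufficient, the theorem would cover Carnot groups of every step. Second, the level sets of the centered maximal function are not unions of the averaging balls, so the argument does not apply to that operator. Finally, the continuity of $f\mapsto\nabla\mathcal Mf$ in these spaces has not been addressed.

## Appendix A: Minkowski operations and variation

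Assumptions M hold at a finite scale $R$. By (M2) and Bernoulli's inequality,

$$\mu\big((A\oplus rB)\setminus(A\oplus sB)\big)\le N(1-s/r)\,\mu(A\oplus rB),\qquad0<s<r\le R.\tag{A.1}$$

Taking $A$ to be a point or a ball shows that spheres are null sets. It also shows that $\mu$ is doubling for radii up to any fixed multiple of $R$. Thus means over balls depend continuously on the center and the radius. The Lebesgue density theorem holds, and $\mathcal M_R$ is locally bounded on $L^q$ for $q>1$.

In a geodesic space, doubling and (M3) imply a Sobolev inequality on the same ball (Hajłasz and Koskela, 2000, Chapter 9). That is, there is $\kappa>1$ such that, for every ball $D$ of radius $t\le R$,

$$\Big(\frac1{\mu(D)}\int_D|u-u_D|^\kappa\,d\mu\Big)^{1/\kappa}\lesssim\frac t{\mu(D)}\int_D\operatorname{lip}u\,d\mu .\tag{A.2}$$

Approximating an indicator function gives the relative isoperimetric inequality

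$$\Big(\frac{\min\{\mu(D\cap E),\mu(D\setminus E)\}}{\mu(D)}\Big)^{1/\kappa}\mu(D)\lesssim t\,P(E,D).\tag{A.3}$$

The first lemma bounds the part of a boundary that is touched by balls of one size.

**Lemma A.1.** *Let $\Omega$ be open, let $8\varepsilon<2^k<2R$, and let $Q$ be a ball of radius $2^{k-3}$. Let $\Sigma\subset X\setminus\Omega$. Suppose that each $x\in\Sigma$ admits a ball $B_t(z)\subset\Omega$ with $z\in Q$ and $d(x,z)=t\in(2^{k-1},2^k]$. Then*
$$\mu(\Sigma\oplus\varepsilon B)\lesssim\varepsilon2^{-k}\mu(Q).$$

*Proof.* Put $a=2^{k-2}>2\varepsilon$. By (2.1), each $x\in\Sigma$ is at distance $a$ from the center of a ball of radius $a$ contained in $B_t(z)$. Let $A$ be the set of these centers. Since $A\oplus aB\subset\Omega$, we have $d(x,A)=a$ for all $x\in\Sigma$. Hence
$$\Sigma\oplus\varepsilon B\subset\big(A\oplus(a+\varepsilon)B\big)\setminus\big(A\oplus(a-\varepsilon)B\big).$$
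As $a+\varepsilon<R$ and $A\oplus(a+\varepsilon)B\subset16Q$, the claim follows from (A.1) and doubling. ∎

For a locally bounded function $u$, put $O_\varepsilon u(y)=\sup_{B_\varepsilon(y)}u-\inf_{B_\varepsilon(y)}u$.

**Lemma A.2.** *If $u$ is Borel and locally bounded, and $U$ is bounded and open, then*
$$\|Du\|(U)\lesssim\liminf_{\varepsilon\to0}\frac1\varepsilon\int_UO_\varepsilon u\,d\mu .$$

*Proof.* Let $u_\varepsilon(y)$ be the mean of $u$ with respect to the weight $(\varepsilon/2-d(y,\cdot))_+$. The weight is $1$-Lipschitz in $y$, and its integral is comparable to $\varepsilon\mu(B_\varepsilon(y))$. So $u_\varepsilon$ is locally Lipschitz, with $\operatorname{lip}u_\varepsilon\lesssim\varepsilon^{-1}O_\varepsilon u$ and $|u_\varepsilon-u|\le O_\varepsilon u$. If the lower limit is finite, then $u_\varepsilon\to u$ in $L^1(U)$ along a sequence that attains it. ∎

## Appendix B: Proofs of the main results

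### B.1 Proofs of Propositions 4.2 and 4.3

*Proof of Proposition 4.2.* We use Ekeland's principle (Ekeland, 1974). Let $\Phi\ge0$ be lower semicontinuous on a complete metric space, let $\Phi(g)<\infty$ and let $r>0$. Then there is $h$ such that
$$\Phi(h)+r^{-1}\operatorname{dist}(h,g)\le\Phi(g),\qquad\Phi(h)\le\Phi(w)+r^{-1}\operatorname{dist}(w,h)\quad\text{for all }w.$$

Apply this on $L^1(V)$ with $\Phi(u)=\|Du\|(V)$. Start from $h_{k_0-1}=f$, and obtain $h_k$ from $g=h_{k-1}$ with $r=2^k$. Each $h_k$ is $2^k$-stable. Telescoping gives $\sum_j2^{-j}\|h_j-h_{j-1}\|_{L^1(V)}\le\|Df\|(V)$. Therefore
$$\sum_k2^{-k}\|f-h_k\|_{L^1(V)}\le\sum_j\|h_j-h_{j-1}\|_{L^1(V)}\sum_{k\ge j}2^{-k}\le2\|Df\|(V).\qquad∎$$

*Proof of Proposition 4.3.* We first show that, whenever $B_{2s}(y)$ is admissible,

$$P(E,B_s(y))\le\frac2s\,\mu\big(E\cap B_{2s}(y)\big).\tag{B.1}$$

Fix $\delta>0$, and put $v=\min\{(h-\tau)_+,\delta\}$ and $\varphi=\min\{1,(2-d(\cdot,y)/s)_+\}$. The coarea formula gives $\|Dh\|(V)=\|Dv\|(V)+\|D(h-v)\|(V)$. Use (3.1) with $w=(h-v)+(1-\varphi)v$. By subadditivity,
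$$\|Dv\|(V)\le\|D((1-\varphi)v)\|(V)+\frac1r\int_{B_{2s}(y)}v\,d\mu .$$

Take locally Lipschitz functions $v_j\to v$ with $0\le v_j\le\delta$ and $\int_V\operatorname{lip}v_j\,d\mu\to\|Dv\|(V)$. They satisfy
$$\operatorname{lip}\big((1-\varphi)v_j\big)\le\mathbb 1_{V\setminus B_s(y)}\operatorname{lip}v_j+v_j\operatorname{lip}\varphi .$$
Since $\liminf_j\int_{B_s(y)}\operatorname{lip}v_j\,d\mu\ge\|Dv\|(B_s(y))$, it follows that
$$\|D((1-\varphi)v)\|(V)\le\|Dv\|(V)-\|Dv\|(B_s(y))+\frac1s\int_{B_{2s}(y)}v\,d\mu .$$

As $s\le r$, we obtain $\|Dv\|(B_s(y))\le(2/s)\int_{B_{2s}(y)}v\,d\mu$. Divide by $\delta$ and let $\delta\to0$. Lower semicontinuity gives (B.1) for $\{h>\tau\}$. Letting the level increase to $\tau$ gives it for $\{h\ge\tau\}$. The other two sets are obtained from $-h$, which is also $r$-stable.

(a) Let $y\in D$ be a density point of $E$, and put $g(s)=\mu(E\cap B_s(y))/\mu(B_s(y))$. This function is continuous and tends to $1$ as $s\to0$. Let $\alpha\le1/2$ and suppose that $g(t)<2^{-N}\alpha$. Then $g<\alpha$ on $[t/2,t]$.

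Let $s<t/2$ be the largest radius in $(0,t]$ with $g(s)=\alpha$. Then $g(2s)<\alpha$, so (A.3) and (B.1) yield
$$\alpha^{1/\kappa}\mu(B_s(y))\lesssim s\,P(E,B_s(y))\le2\alpha\,\mu(B_{2s}(y))\lesssim\alpha\,\mu(B_s(y)).$$
This is impossible for a sufficiently small constant $\alpha$. Hence $g(t)\ge2^{-N}\alpha$, and (a) follows by doubling.

(b) Let $\eta\le1/2$. Take a maximal $\eta t$-separated set $\{z_i\}$ in $2D$, and put $D_i=B_{\eta t}(z_i)$. These balls cover $2D$. The balls $2D_i$ lie in $3D$, and their overlap is bounded independently of $\eta$.

Call $D_i$ *mixed* if both $D_i\cap E$ and $D_i\setminus E$ have positive measure. By (a) and (A.3), a mixed ball satisfies $\mu(D_i)\lesssim\eta t\,P(E,2D_i)$. By (B.1), the mixed balls then have total measure at most
$$C\eta t\,P(E,3D)\le C'\eta\,\mu(2D).$$
Choose $\eta=\eta_0$ with $C'\eta_0<c_0$. By (a), some $D_i$ meets $E$ in positive measure and is not mixed. ∎

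### B.2 Proof of Proposition 4.4

Write $S(D)$ and $I(D)$ for the essential supremum and infimum of $h$ on a ball $D$, and put $\operatorname{osc}(D)=S(D)-I(D)$. Integrating Proposition 4.3(a) over the levels above and below $\lambda$ gives

$$\mu(2D)\operatorname{osc}(D)\le c_0^{-1}\int_{2D}|h-\lambda|\,d\mu\tag{B.2}$$

whenever $2D$ is admissible. For $A\subset G$, denote the right-hand side of (4.1), taken over $A$, by
$$\Gamma(A)=\int_A|f-h|\,d\mu+\int_\lambda^\infty\!\!\int_A\omega_\tau\,dP(L(\tau),\cdot)\,d\tau .$$

The next lemma carries out Steps 2 and 3 of the scheme.

**Lemma B.1.** *For each $\theta\in(0,1)$ there is $C_\theta$ with the following property. Let $W$ be a ball such that $12W$ is admissible and contained in $G$. Let $J(W)=(I(W),S(W))\cap(\lambda,\infty)$. Then*
$$\mu(W)\,|J(W)|\le\theta\,\mu(W)\operatorname{osc}(6W)+C_\theta\,\Gamma(6W).$$

*Proof.* We may assume that $J(W)$ is nonempty, so that $\operatorname{osc}(6W)>0$. Let $t$ be the radius of $W$, and put $e=\int_{6W}|f-h|\,d\mu$.

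Take a maximal $\eta_0t/2$-separated set $\{z_i\}$ in $2W$. By doubling, it has at most $n_0\lesssim1$ points, and the balls $D_i=B_{\eta_0t/2}(z_i)$ satisfy $\mu(D_i)\ge c_1\mu(W)$. Put
$$\gamma=\frac{\theta\operatorname{osc}(6W)}{2n_0}+\frac e{c_1\mu(W)}.$$

Discard the levels within distance $\gamma$ of some $I(D_i)$, and the countably many levels with $\mu(6W\cap\{h=\tau\})>0$. The discarded set has length at most $\theta\operatorname{osc}(6W)+Ce/\mu(W)$. Let $\tau\in J(W)$ be a remaining level.

*Inflation.* By Proposition 4.3(b), some $i$ satisfies $I(D_i)\ge\tau$, and hence $I(D_i)>\tau+\gamma$. Let $s$ be the largest radius such that $h\ge\tau$ almost everywhere on $B_s(z_i)$. Since $\tau>I(W)$, we have $\eta_0t/2\le s\le3t$.

Let $\delta=\eta t$, with $\eta\le1/6$ to be chosen, and put $H=B_{s+6\delta}(z_i)\subset6W$. By (A.1), $\mu(H\setminus B_s(z_i))\le C_1\eta\,\mu(W)$. Almost everywhere, $h-\tau$ exceeds $\gamma$ on $D_i$, is nonnegative on $B_s(z_i)$, and is at least $-\operatorname{osc}(6W)$ on $H$. Therefore
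$$\int_H(f-\tau)\,d\mu\ge c_1\gamma\,\mu(W)-C_1\eta\operatorname{osc}(6W)\,\mu(W)-e .$$
Fix $\eta$ with $C_1\eta<c_1\theta/(2n_0)$. The right-hand side is then positive. Since $H$ has radius at most $4t\le R$, we conclude that $H\subset\Omega(\tau)$.

*A piece of boundary inside $H$.* By the maximality of $s$, the set $\{h<\tau\}$ has a density point $p\in B_{s+\delta}(z_i)$. The ball $B_{2\delta}(p)$ also meets $B_s(z_i)$, because $X$ is geodesic. So both $\{h<\tau\}$ and $\{h>\tau\}$ have positive measure in $B_{2\delta}(p)$. By Proposition 4.3(a), each of them fills a fraction at least $c_0$ of $D=B_{4\delta}(p)$.

Since $D\oplus\delta B\subset H$, we have $\omega_\tau\ge\delta$ on $D$. By doubling, $\mu(D)\ge c_\theta\mu(W)$, where $c_\theta$ does not depend on $\tau$.

Now discard also the levels for which
$$\mu\big(6W\cap(L(\tau)\,\triangle\,\{h>\tau\})\big)\ge\tfrac12c_0c_\theta\,\mu(W).$$
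The left-hand side has integral $e$ over $\tau\in\mathbb R$. So these levels form a set of length at most $C_\theta e/\mu(W)$.

For every level that is left, $L(\tau)$ and its complement each fill a fraction at least $c_0/2$ of $D$. Then (A.3) gives
$$\int_{6W}\omega_\tau\,dP(L(\tau),\cdot)\ge\delta\,P(L(\tau),D)\gtrsim\mu(D)\ge c_\theta\,\mu(W).$$
Integrating over these levels bounds their length by $C_\theta\Gamma(6W)/\mu(W)$. Adding the lengths of the discarded sets proves the lemma. ∎

*Proof of Proposition 4.4.* We use a standard Whitney chain argument. Let $G=B_r(z)$. For $y\in G$, put $\rho(y)=r-d(y,z)$ and $W_y=B_{\rho(y)/24}(y)$.

Choose a maximal family of points $y_j\in G$, containing $y_0=z$, for which the balls $\frac13W_{y_j}$ are disjoint. Write $W_j=W_{y_j}$. Since $\rho$ is $1$-Lipschitz, maximality implies that the $W_j$ cover $G$. The balls $12W_j$ lie in $G$ and are admissible. They have bounded overlap, because $\rho$ is comparable to $\rho(y_j)$ on $12W_j$.

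Fix $y\in G$ and a geodesic from $y$ to $z$. By connectedness, there is a finite chain of distinct balls $W_j$, all meeting the geodesic, that starts at $W_0$ and ends at a ball containing $y$, and in which consecutive balls intersect. If $W_j$ meets the geodesic at $y'$, then
$$d(y,y')=\rho(y')-\rho(y)<\tfrac{25}{24}\rho(y_j),$$
so $y\in26W_j$.

Nonempty open sets have positive measure, and the essential oscillation of $(h-\lambda)_+$ on $W_j$ is $|J(W_j)|$. Hence, for almost every $y\in G$,
$$(h(y)-\lambda)_+\le(I(W_0)-\lambda)_++\sum_j|J(W_j)|\,\mathbb 1_{26W_j}(y).$$

We have $\mu(W_0)\ge24^{-N}\mu(G)=2\alpha_0\mu(G)$. By hypothesis, $f\le\lambda$ on at least half of $W_0$. This gives $\mu(G)(I(W_0)-\lambda)_+\lesssim\int_G|f-h|\,d\mu$. Integrating the previous bound, we find
$$\int_G(h-\lambda)_+\,d\mu\lesssim\int_G|f-h|\,d\mu+\sum_j\mu(W_j)\,|J(W_j)| .$$

Apply Lemma B.1 to each term, then (B.2) with $D=6W_j$, and then the bounded overlap. The result is
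$$\int_G(h-\lambda)_+\,d\mu\le C\theta\int_G|h-\lambda|\,d\mu+C_\theta\,\Gamma(G),$$
where $C$ does not depend on $\theta$. Finally, $\int_G|f-\lambda|\,d\mu=2\int_G(f-\lambda)_+\,d\mu$, because $\lambda=f_G$. Replacing $h$ by $f$ on both sides gives
$$\int_G|f-\lambda|\,d\mu\le2C\theta\int_G|f-\lambda|\,d\mu+C'_\theta\,\Gamma(G).$$
Choose $\theta$ with $2C\theta\le1/2$ and absorb the first term. ∎

### B.3 Proof of Theorem 4.1

Assume first that $f\ge0$ is Lipschitz. Put $u=\mathcal M_Rf$ and $V=U\oplus3RB$, and fix $\varepsilon<R/17$. Take the pilots $h_k$ of Proposition 4.2 for all $k$ with $2^k>8\varepsilon$.

For $\lambda\in\mathbb R$, let
$$T_\lambda=\Big\{y\in U:\ \inf_{B_\varepsilon(y)}u<\lambda<\sup_{B_\varepsilon(y)}u\Big\},$$
so that $\int_UO_\varepsilon u\,d\mu=\int\mu(T_\lambda)\,d\lambda$. Balls are connected, so each point of $T_\lambda$ is within distance $\varepsilon$ of a point $x\in\partial\Omega(\lambda)\cap(U\oplus\varepsilon B)$. Such a point satisfies $f(x)\le u(x)\le\lambda$. We sort these boundary points into three types.

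*Type 0: $f\ge\lambda$ somewhere in $B_{16\varepsilon}(x)$.* If $d(y,x)<\varepsilon$, then $\lambda$ lies between the infimum and the supremum of $f$ on $B_{17\varepsilon}(y)$. So these points contribute at most $\int_UO_{17\varepsilon}f\,d\mu$ to $\int\mu(T_\lambda)\,d\lambda$.

Every other boundary point $x$ admits a ball $G=B_r(z)\subset V$ with

$$G\subset\Omega(\lambda),\qquad d(x,z)=r,\qquad f_G=\lambda,\qquad8\varepsilon<r\le R.\tag{B.3}$$

To see this, take balls of radius at most $R$, with mean above $\lambda$, whose distance to $x$ tends to zero. Along a subsequence their centers and radii converge. The limit radius is positive, because $f(x)<\lambda$.

Each point of the limit ball $G$ eventually lies in the approximating balls, so $G\subset\Omega(\lambda)$. As $x\notin\Omega(\lambda)$, this forces $d(x,z)=r$. By continuity $f_G\ge\lambda$. If the inequality were strict, moving the center slightly towards $x$ would give $u(x)>\lambda$. Lastly, $r>8\varepsilon$ because $f<\lambda$ on $B_{16\varepsilon}(x)$.

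*Type 1: $\mu(G\cap L(\lambda))>\alpha_0\mu(G)$.* Consider the balls $B_t(z_t)$ of (2.1). The fraction of $B_t(z_t)$ occupied by $L(\lambda)$ is continuous in $t$. It vanishes at $t=8\varepsilon$, so it equals $\alpha_0$ for some $t\in(8\varepsilon,r]$. Assign this ball $B_t(z_t)$ to $x$.

Let $\beta=\alpha_0/(2N)$ and $D=B_{(1-\beta)t}(z_t)$. By (A.1), both $D\cap L(\lambda)$ and $D\setminus L(\lambda)$ have measure at least $\frac12\alpha_0\mu(B_t(z_t))$. Thus, by (A.3),

$$t^{-1}\mu(B_t(z_t))\lesssim P(L(\lambda),D),\qquad\text{and}\qquad\beta t\le\omega_\lambda\le2t\ \text{ on }D.\tag{B.4}$$

*Type 2: $\mu(G\cap L(\lambda))\le\alpha_0\mu(G)$.* Assign the ball $G$ itself to $x$.

*Grouping by scale and position.* For each $k$ with $8\varepsilon<2^k<2R$, take a maximal $2^{k-3}$-separated subset of $X$. Let $\mathcal Q_k$ be the family of balls of radius $2^{k-3}$ centered at its points. This family covers $X$, and the balls $16Q$, $Q\in\mathcal Q_k$, have bounded overlap.

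Attach a point $x$ of type 1 or 2 to some $Q\in\mathcal Q_k$ that contains the center of its assigned ball, where $k$ is such that the radius of that ball lies in $(2^{k-1},2^k]$. The assigned ball contains $Q$ and is contained in $V\cap16Q$. By Lemma A.1, for each fixed $\lambda$, the points attached to $Q$ account for a part of $T_\lambda$ of measure at most $C\varepsilon2^{-k}\mu(Q)$.

*The sum for type 1.* If a point of type 1 at level $\lambda$ is attached to $Q\in\mathcal Q_k$, then (B.4) gives
$$2^{-k}\mu(Q)\lesssim P\big(L(\lambda),\,V\cap16Q\cap\{\beta2^{k-1}\le\omega_\lambda\le2^{k+1}\}\big).$$
The sets on the right have bounded overlap as $k$ and $Q$ vary. So type 1 accounts for at most $C\varepsilon P(L(\lambda),V)$ in $\mu(T_\lambda)$. By the coarea formula, its total contribution is at most $C\varepsilon\|Df\|(V)$.

*The sum for type 2.* Suppose that a point $x$ of type 2 at level $\lambda$ is attached to $Q\in\mathcal Q_k$. For $\tau\ge\lambda$ we have $x\notin\Omega(\tau)$, so $\omega_\tau\le2^{k+1}$ on $G$. Proposition 4.4, applied with $h=h_k$, yields
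$$\mu(Q)\,|\lambda-f_Q|\le\int_G|f-\lambda|\,d\mu\lesssim\Gamma_Q ,$$
where
$$\Gamma_Q=\int_{V\cap16Q}|f-h_k|\,d\mu+\int_{\mathbb R}\int_{V\cap16Q}\omega_\tau\,\mathbb 1_{\{\omega_\tau\le2^{k+1}\}}\,dP(L(\tau),\cdot)\,d\tau .$$

The quantity $\Gamma_Q$ does not depend on $x$ or $\lambda$. Hence all levels at which a point of type 2 is attached to $Q$ lie in one interval of length at most $C\Gamma_Q/\mu(Q)$. The total contribution of type 2 is therefore at most $C\varepsilon\sum_k\sum_{Q\in\mathcal Q_k}2^{-k}\Gamma_Q$.

For every $\omega\ge0$,
$$\sum_{k\in\mathbb Z}2^{-k}\omega\,\mathbb 1_{\{\omega\le2^{k+1}\}}\le4 .$$
By bounded overlap, Proposition 4.2 and the coarea formula,
$$\sum_k\sum_{Q\in\mathcal Q_k}2^{-k}\Gamma_Q\lesssim\sum_k2^{-k}\|f-h_k\|_{L^1(V)}+\int_{\mathbb R}P(L(\tau),V)\,d\tau\lesssim\|Df\|(V).$$

*Conclusion.* The three types together give
$$\frac1\varepsilon\int_UO_\varepsilon u\,d\mu\le\frac1\varepsilon\int_UO_{17\varepsilon}f\,d\mu+C\|Df\|(V).$$
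The functions $\varepsilon^{-1}O_{17\varepsilon}f$ are uniformly bounded, and their upper limit as $\varepsilon\to0$ is at most $34\operatorname{lip}f$. The reverse Fatou lemma and Lemma A.2 now show that

$$\|D\mathcal M_Rf\|(U)\lesssim\int_V\operatorname{lip}f\,d\mu .\tag{B.5}$$

For a general $f$, put $V'=U\oplus4RB$. Choose locally Lipschitz functions $f_j\ge0$ with $f_j\to|f|$ in $L^1_{\rm loc}(V')$ and $\limsup_j\int_{V'}\operatorname{lip}f_j\,d\mu\le\|Df\|(V')$. Each $f_j$ is Lipschitz on the compact set $\overline V\subset V'$, so this restriction has a nonnegative Lipschitz extension to $X$. The values of $\mathcal M_Rf_j$ on $U$ do not depend on the extension.

By (A.2), applied on a finite cover of $\overline V$ by small balls, the sequence is bounded in $L^\kappa(V)$. It therefore converges to $|f|$ in $L^q(V)$ for $1<q<\kappa$. The maximal theorem gives $\mathcal M_Rf_j\to\mathcal M_Rf$ in $L^q(U)$. Inequality (B.5) and lower semicontinuity complete the proof. ∎

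### B.4 Proof of Theorem 4.2

Let $\mathcal M^\rho f$ be the supremum in (1.1) over the balls of radius at least $\rho$. By (M2),
$$\mathcal M^\rho f(x)\le\frac{2^N\|f\|_{L^1}}{\mu(B_\rho(x))},\qquad\mathcal M^\rho f(y)\ge\Big(1+\frac{d(x,y)}\rho\Big)^{-N}\mathcal M^\rho f(x).$$
The second inequality follows by increasing the radius of a ball containing $x$ by $d(x,y)$. So $\mathcal M^\rho f$ is locally Lipschitz, and $\mathcal Mf=\max\{\mathcal M_\rho f,\mathcal M^\rho f\}$ is locally integrable.

By monotone convergence, $\mathcal M_Rf\to\mathcal Mf$ in $L^1_{\rm loc}$ as $R\to\infty$. Theorem 4.1 and lower semicontinuity give $\|D\mathcal Mf\|(U)\le C\|Df\|(X)$ for every bounded open $U$. This proves the inequality.

Suppose now that $\|Df\|\ll\mu$, and let $F$ be compact with $\mu(F)=0$. Since $\mathcal M^\rho f$ is locally Lipschitz, $\|D\mathcal M^\rho f\|(F)=0$. Theorem 4.1 with $U=F\oplus\rho B$ gives
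$$\|D\mathcal Mf\|(F)\le\|D\mathcal M_\rho f\|(F)\le C\|Df\|(F\oplus5\rho B).$$
As $\rho\to0$, the right-hand side tends to $C\|Df\|(F)=0$. Inner regularity finishes the proof. ∎

## Appendix C: Relation between Assumptions M and curvature

Given $a\in X$, a set $F$ and $\theta\in(0,1)$, let $Z_\theta(a,F)$ be the set of points that lie at a fraction $\theta$ of the way along some geodesic from $a$ to a point of $F$. The *measure contraction property* at scale $R$ states that

$$\mu\big(Z_\theta(a,F)\big)\ge\theta^N\mu(F)\tag{C.1}$$

for all $a$ and $\theta$ and all bounded Borel sets $F\subset B_R(a)$. The left-hand side is an outer measure.

The next lemma uses the decomposition into Voronoi cells, which is classical for Euclidean parallel sets (see Stachó, 1976).

**Lemma C.1.** *Under (M1), property (C.1) implies (M2).*

*Proof.* By separability and monotone convergence, it suffices to take $A=\{a_1,\dots,a_m\}$. Let $V_i$ be the set of points whose nearest point of $A$ is $a_i$, with ties resolved in favor of the smallest index.

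If $y\in V_i$ and $y'$ lies on a geodesic from $a_i$ to $y$, then
$$d(y',a_j)\ge d(y,a_j)-d(y,y')\ge d(y,a_i)-d(y,y')=d(y',a_i).$$
The second inequality is strict when $j<i$, so $y'\in V_i$. Consequently,
$$Z_{s/r}\big(a_i,V_i\cap B_r(a_i)\big)\subset V_i\cap B_s(a_i).$$
Apply (C.1) and sum over $i$. ∎

*Proof of Proposition 4.1.* Assumption (M1) is standard in all the cases. By Lemma C.1, it remains to recall (C.1) and (M3).

For Heisenberg groups, (C.1) is due to Juillet (2009). For all Carnot groups of step two it holds, with some finite $N$, by Badreddine and Rifford (2020). Inequality (M3) in Carnot groups goes back to Jerison (1986); see also Hajłasz and Koskela (2000, Chapter 11). In $CD(0,N)$ spaces, both properties are proved by Rajala (2012).

On a manifold with $\operatorname{Ric}\ge-(n-1)K^2$, inequality (M3) holds with a constant depending only on $n$ and $KR$ (Buser, 1982). Bishop's comparison bounds the contraction factor at distance $\ell\le R$ from below by
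$$\theta\Big(\frac{\sinh(\theta K\ell)}{\sinh(K\ell)}\Big)^{n-1}\ge\theta^{\,n+(n-1)KR},$$
where we used $s\coth s\le1+s$. For $K=0$ the factor is at least $\theta^n$ at all distances. This proves (b) and the last assertion.

For (d), take $R$ equal to twice the diameter. Every ball of radius at least $R$ is the whole manifold, so (M2) and (M3) extend to all larger radii. ∎

## References

Aldaz, J. M. and Pérez Lázaro, J. (2007). Functions of bounded variation, the derivative of the one dimensional maximal function, and applications to inequalities. *Trans. Amer. Math. Soc.* 359.

Ambrosio, L. and Di Marino, S. (2014). Equivalent definitions of BV space and of total variation on metric measure spaces. *J. Funct. Anal.* 266.

Badreddine, Z. and Rifford, L. (2020). Measure contraction properties for two-step analytic sub-Riemannian structures and Lipschitz Carnot groups. *Ann. Inst. Fourier* 70.

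Bolón, D. et al. (2024). Granulometric smoothing on manifolds. arXiv:2407.07559.

Buckley, S. M. (1999). Is the maximal function of a Lipschitz function continuous? *Ann. Acad. Sci. Fenn. Math.* 24.

Buser, P. (1982). A note on the isoperimetric constant. *Ann. Sci. École Norm. Sup.* 15.

Carneiro, E. and González-Riquelme, C. (2021). Gradient bounds for radial maximal functions. *Ann. Fenn. Math.* 46.

David, G. and Semmes, S. (1998). Quasiminimal surfaces of codimension 1 and John domains. *Pacific J. Math.* 183.

Ekeland, I. (1974). On the variational principle. *J. Math. Anal. Appl.* 47.

Hajłasz, P. and Koskela, P. (2000). Sobolev met Poincaré. *Mem. Amer. Math. Soc.* 145.

Hajłasz, P. and Onninen, J. (2004). On boundedness of maximal functions in Sobolev spaces. *Ann. Acad. Sci. Fenn. Math.* 29.

Jerison, D. (1986). The Poincaré inequality for vector fields satisfying Hörmander's condition. *Duke Math. J.* 53.

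Juillet, N. (2009). Geometric inequalities and generalized Ricci bounds in the Heisenberg group. *Int. Math. Res. Not.*

Kinnunen, J. (1997). The Hardy–Littlewood maximal function of a Sobolev function. *Israel J. Math.* 100.

Kinnunen, J., Korte, R., Lorent, A. and Shanmugalingam, N. (2013). Regularity of sets with quasiminimal boundary surfaces in metric spaces. *J. Geom. Anal.* 23.

Kinnunen, J. and Tuominen, H. (2007). Pointwise behaviour of $M^{1,1}$ Sobolev functions. *Math. Z.* 257.

Kurka, O. (2015). On the variation of the Hardy–Littlewood maximal function. *Ann. Acad. Sci. Fenn. Math.* 40.

Lahti, P. (2021). On the regularity of the maximal function of a BV function. arXiv:2007.05752.

Long, Z. (2026). Endpoint gradient bounds for centered convex maximal operators and probability kernels. arXiv:2610.35760.

Luiro, H. (2018). The variation of the maximal function of a radial function. *Ark. Mat.* 56.

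Miranda, M., Jr. (2003). Functions of bounded variation on "good" metric spaces. *J. Math. Pures Appl.* 82.

OpenAI (2026). An endpoint gradient bound for the centered disk maximal operator. Preprint, github.com/openai/math.

Rajala, T. (2012). Interpolated measures with bounded density in metric spaces satisfying the curvature-dimension conditions of Sturm. *J. Funct. Anal.* 263.

Stachó, L. L. (1976). On the volume function of parallel sets. *Acta Sci. Math. (Szeged)* 38.

Tanaka, H. (2002). A remark on the derivative of the one-dimensional Hardy–Littlewood maximal function. *Bull. Austral. Math. Soc.* 65.

Walther, G. (1997). Granulometric smoothing. *Ann. Statist.* 25.

Weigt, J. (2022). Variation of the uncentered maximal characteristic function. *Rev. Mat. Iberoam.* 38.

Weigt, J. (2025). The variation of the uncentered maximal operator with respect to cubes. *J. Eur. Math. Soc.*; arXiv:2109.10747.

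Young, R. (2018). Quantitative nonorientability of embedded cycles. *Duke Math. J.* 167.
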